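\documentclass[11pt]{amsart}

\usepackage{amsmath, amsthm, amssymb}
\usepackage[T1]{fontenc}
\usepackage[colorlinks]{hyperref}
\usepackage[hcentering, vcentering, total={5.9in, 8.2in}]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{theorem}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Orb}{\mathcal{O}}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\tb}{tb}
\DeclareMathOperator{\rot}{rot}
\DeclareMathOperator{\slk}{sl}

\begin{document}

\title{Taut foliations on a family of hyperbolic 3-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

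\begin{abstract}
We use the classification of tight contact structures to classify the coorientable taut foliations on $n$-surgery on the figure-eight knot, for every integer $n\geq5$. Each one is a blow-up of a single Anosov foliation. We also show that none of them is of class $C^2$. Hence there are infinitely many closed hyperbolic $3$-manifolds that admit taut foliations but no smooth taut foliation.
\end{abstract}

\maketitle

\section{Introduction}

A codimension one foliation of a closed $3$-manifold is \emph{taut} if each leaf meets a closed transversal. Eliashberg and Thurston \cite{ET} showed that a coorientable taut foliation of class $C^2$, other than the foliation of $S^1\times S^2$ by spheres, can be approximated by tight contact structures of both signs. Bowden \cite{Bowden} and Kazez and Roberts \cite{KR17} removed the smoothness assumption. Unless a regularity is specified, our foliations are only topological.

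Much is known about the existence of taut foliations, beginning with the work of Gabai \cite{Gabai}. Classification results are rarer. For torus bundles with Anosov monodromy, Ghys and Sergiescu \cite{GS} classified the smooth foliations without compact leaves. For unit tangent bundles of hyperbolic surfaces, the corresponding rigidity theorems are due to Matsumoto \cite{Matsumoto} and Ghys \cite{Ghys87,Ghys93}. Among graph manifolds, Brittenham, Naimi and Roberts \cite{BNR} found examples that have taut foliations but none of class $C^2$.

Among hyperbolic manifolds, Roberts, Shareshian and Stein \cite{RSS} found examples with no taut foliation at all. For surgeries on the figure-eight knot, Schwider \cite{Schwider} gave a finite list of branched surfaces carrying the essential laminations, and Yu \cite{Yu} used it to classify the Anosov flows. To our knowledge, however, taut foliations have not been classified on any closed hyperbolic manifold that has one. It was also unknown whether such a manifold must have a smooth one.

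Tight contact structures are better understood. Conway and Min \cite{CM} classified them on most surgeries on the figure-eight knot, and Min and Nonino \cite{MN} did so on a family of surgeries on the Whitehead link. Motivated by the L-space conjecture \cite{BGW,Juhasz}, Min and Nonino proposed that a hyperbolic manifold has a universally tight contact structure exactly when it is not an L-space. Baldwin, Sivek and Zung \cite{BSZ} gave counterexamples, so one contact structure is not enough to detect a taut foliation. Pairs of contact structures do better: building on work of Colin and Firmo \cite{CF}, Massoni \cite{Massoni} constructed a taut foliation from a positive and a negative contact structure in a suitable relative position. A classification of contact structures says nothing about relative positions, and this leads to the following question.

\begin{question}\label{q:main}
Can the taut foliations on a hyperbolic $3$-manifold be recovered from the isotopy classes of its positive and negative tight contact structures?
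\end{question}

We answer it affirmatively for an infinite family. Let $M(n)$ be the result of $n$-surgery on the figure-eight knot, where
\[
n\in\Z,\qquad n\geq5 .
\]
It is a hyperbolic rational homology sphere \cite{Thurston:notes}. Goodman \cite{Goodman} constructed an Anosov flow on it, and we write $\F_n$ for the weak stable foliation of this flow.

Any foliation can be modified by thickening some of its leaves, so we need one definition. Let $\F$ and $\G$ be taut foliations of $M$, with lifts $\wt\F$ and $\wt\G$ to the universal cover $\wt M$. We say that $\G$ \emph{collapses onto} $\F$ if the leaf spaces of $\wt\G$ and $\wt\F$ are lines and there is a continuous map $\wt M\to\wt M$ that
\begin{itemize}
\item commutes with the deck transformations,
\item sends each leaf of $\wt\G$ homeomorphically onto a leaf of $\wt\F$, and
\item induces a monotone surjection of leaf spaces.
\end{itemize}
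In this case $\G$ is a Denjoy blow-up of $\F$ along at most countably many leaves.

\begin{theorem}\label{thm:main}
Let $n\geq5$. Every coorientable taut foliation of $M(n)$ collapses onto $\F_n$. If all of its leaves are dense, then it is topologically isotopic to $\F_n$.
\end{theorem}

\begin{remark}
Conversely, every Denjoy blow-up of $\F_n$ is taut. When $n$ is odd, we have $H^1(M(n);\Z/2)=0$, so every foliation is coorientable and Theorem~\ref{thm:main} describes all taut foliations of $M(n)$.
\end{remark}

In Section~\ref{sec:pair} we deduce from \cite{CM} that $M(n)$ has only one pair of homotopic tight contact structures of opposite signs, up to isotopy and coorientation. In Section~\ref{sec:classification} we show that this pair determines the foliation. We lift a closed transversal of an unknown foliation $\G$ to a solid torus cover and apply the Bennequin inequality to both contact structures. The two inequalities point in opposite directions, and together they prevent the transversal from travelling backwards in the leaf space of $\wt\F_n$. This traps each leaf of $\wt\G$ near a leaf of $\wt\F_n$.

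The argument is not specific to $M(n)$. Skew Anosov flows and their bi-contact structures are reviewed in Section~\ref{subsec:anosov}.

\begin{theorem}\label{thm:rigidity}
Let $M$ be a rational homology sphere with a skew Anosov flow. Let $\F$ be its weak stable foliation and $(\xi_+,\xi_-)$ its bi-contact structure. Let $\G$ be a coorientable taut foliation of class $C^1$. Suppose $T\G$ is a uniform limit of contact structures isotopic to $\xi_+$, and also of contact structures isotopic to $\xi_-$. Then $\G$ collapses onto $\F$.
\end{theorem}

The closest earlier result is that of Bowden and Colin \cite{BC}, who recover an Anosov flow, among Anosov flows, from the separate isotopy classes of its two contact structures. In Theorem~\ref{thm:rigidity} the competitor $\G$ is not assumed to come from a flow, or even to have Hausdorff leaf space. Other rigidity properties of skew Anosov foliations were found by Fenley \cite{Fenley13} and by Bowden and Mann \cite{BM}.

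We also determine how smooth the taut foliations of $M(n)$ can be.

\begin{theorem}\label{thm:smooth}
Let $n\geq5$. Then $M(n)$ has a coorientable taut foliation that is of class $C^{1+\alpha}$ for every $\alpha<1$, but it has no coorientable taut foliation of class $C^2$.
\end{theorem}

A Reebless foliation of a hyperbolic manifold has no torus leaf and is therefore taut. This gives the following.

\begin{corollary}\label{cor:reeb}
Let $n\geq5$ be odd. The closed hyperbolic manifold $M(n)$ has a $C^1$ foliation with all leaves dense, but every $C^2$ foliation of $M(n)$ has a Reeb component.
\end{corollary}

\begin{remark}
The manifolds $M(n)$ are not L-spaces. So the taut foliations predicted by the L-space conjecture cannot be required to be smooth, even for hyperbolic manifolds.
\end{remark}

\section{Contact Topology and Foliation Preliminaries}\label{sec:preliminaries}

We take the basic theory of contact structures and of foliations \cite{Calegari:book} for granted, and collect here the results we need. Throughout, $M$ is a closed connected oriented $3$-manifold other than $S^1\times S^2$, and $\Gamma=\pi_1(M)$. Distances in $\wt M$ are measured in a metric lifted from $M$.

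\subsection{Transverse knots and Stein fillings}
The self-linking number $\slk(K)$ of a transverse knot in $(S^3,\xi_{std})$ is the linking number of $K$ with its push-off along a global non-vanishing section of $\xi_{std}$.

\begin{theorem}[Bennequin \cite{Bennequin}]\label{thm:bennequin}
A transverse unknot $K$ in $(S^3,\xi_{std})$ has $\slk(K)\leq-1$.
\end{theorem}

Legendrian surgery on a link in $(S^3,\xi_{std})$ gives a Stein domain whose first Chern class evaluates on the $2$-handles to the rotation numbers \cite{Gompf}.

\begin{theorem}[Lisca and Mati\'c \cite{LM}]\label{thm:LM}
Two Stein structures on the same $4$-manifold with different first Chern classes induce non-isotopic cooriented contact structures on the boundary.
\end{theorem}

\begin{theorem}[Gompf \cite{Gompf}]\label{thm:theta}
Cooriented plane fields on an oriented rational homology sphere have a homotopy invariant $\theta$. It does not depend on the coorientation, and it changes sign with the orientation of the manifold. For the boundary of a Stein domain $W$, it equals $c_1(W)^2-2\chi(W)-3\sigma(W)$.
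\end{theorem}

\subsection{Taut foliations}\label{subsec:taut}
Let $\G$ be a cooriented taut foliation of $M$ and $\Lambda$ the leaf space of $\wt\G$. Write $\ell<\ell'$ if a positive transversal runs from the leaf $\ell$ to the leaf $\ell'$. We will use the following standard facts, mostly due to Novikov and Palmeira, see \cite[Chapter~4]{Calegari:book}.
\begin{itemize}
\item $\Lambda$ is a simply connected, possibly non-Hausdorff, $1$-manifold, and $<$ is a strict partial order.
\item Each leaf $\ell$ of $\wt\G$ is a properly embedded plane. Its complement has a positive side $\ell^+$ and a negative side $\ell^-$. The union of the leaves in an open interval of $\Lambda$ is a foliated product $\R^2\times\R$.
\item For any $\ell,\ell'\in\Lambda$ there is $\gamma\in\Gamma$ with $\ell<\gamma\ell'$. If $\ell<\gamma\ell$, then $\gamma$ is represented by a positive closed transversal.
\item If $\Lambda$ is a line, then the leaves are \emph{uniformly proper}: the distance between two points within a leaf is bounded in terms of their distance in $\wt M$.
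\end{itemize}

Call $\G$ \emph{regular} if its leaves are smooth and vary continuously in the $C^\infty$ topology, and every point lies on a smooth closed curve transverse to $T\G$. The last condition is equivalent to the existence of a closed $2$-form positive on $T\G$ \cite[Proposition~B.3]{Massoni}, so it survives uniformly small changes of the plane field.

\begin{theorem}[Calegari \cite{Calegari:smoothing}, Colin--Kazez--Roberts \cite{CKR}]\label{thm:regular}
Every cooriented taut foliation is topologically isotopic to a regular one.
\end{theorem}

\begin{theorem}[Bowden \cite{Bowden}, Kazez and Roberts \cite{KR17}]\label{thm:approx}
If $\G$ is regular, then $T\G$ is a uniform limit of positive tight contact structures and also of negative tight contact structures.
\end{theorem}

Since $T\G$ need not be uniquely integrable, a topological transversal need not be homotopic to a smooth one. We correct this with a local straightening, as in \cite{CKR,KR19}.

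\begin{lemma}\label{lem:smoothTransversals}
Let $K_1,K_2$ be positive closed transversals of $\G$. Then $\G$ is isotopic to a regular foliation for which $K_1,K_2$ are freely homotopic to disjoint smooth positively transverse knots.
\end{lemma}

\begin{proof}
Make $\G$ regular and fix a smooth positively transverse flow. Homotope each $K_i$ to a staircase in which short leafwise arcs alternate with non-trivial positive flow segments. We can take the leafwise arcs to be embedded and pairwise disjoint.

Let $D$ be a small disk neighborhood of one such arc in its leaf. In flow coordinates, the leaves in a thin box above $D$ are the graphs of an increasing family of functions $f_s\colon D\to\R$, $s\in[0,1]$, with $f_0=0$. Replace $f_s$ by $(1-\chi)f_s+\chi sf_1$, where $\chi$ is a cut-off function on $D$ equal to $1$ near the arc. This changes $\G$ by an isotopy and makes it smooth just above the arc, so the arc can be tilted to a smooth transversal. Do this for every arc and round the corners. If the boxes are thin, then $T\G$ changes very little and the foliation remains regular.
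\end{proof}

\begin{theorem}[Duminy, see \cite{CC}]\label{thm:duminy}
Let $\G$ be a cooriented $C^2$ foliation of $M$. A minimal set that is neither $M$ nor a compact leaf contains a leaf with infinitely many ends.
\end{theorem}

\subsection{Skew Anosov flows}\label{subsec:anosov}
Let $\phi_t$ be a smooth Anosov flow on $M$, generated by $X$. We always assume that its weak foliations are coorientable. They are of class $C^1$ \cite{HP}, and we denote the weak stable foliation by $\F$.

\begin{theorem}[Mitsumatsu \cite{Mitsumatsu}, Eliashberg and Thurston \cite{ET}]\label{thm:bicontact}
There are a positive tight contact structure $\xi_+$ and a negative tight contact structure $\xi_-$ that contain $X$ and are transverse to both weak foliations. In $TM/X$, they lie in different pairs of the quadrants cut out by the stable and unstable directions.
\end{theorem}

We call $(\xi_+,\xi_-)$ the \emph{bi-contact structure} of the flow. Rotating about $X$ shows that $\xi_+$ and $\xi_-$ are homotopic as plane fields.

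By work of Barbot \cite{Barbot95} and Fenley \cite{Fenley94}, the orbit space $\Orb$ of the lifted flow is a plane, and $\wt M\to\Orb$ is a principal $\R$-bundle. The flow is \emph{skew} if there are an orientation-preserving action of $\Gamma$ on $\R$ commuting with $x\mapsto x+1$ and a homeomorphism
\[
\Orb\cong\{(s,u)\in\R^2: s<u<s+1\}
\]
under which $\Gamma$ acts diagonally, and the stable and unstable leaves are the level sets of $s$ and $u$. Let $\pi\colon\wt M\to\R$ be the coordinate $s$, so $\pi$ is the projection to the leaf space of $\wt\F$. For a skew flow, the closed orbits are dense and $\Gamma$ acts minimally on $\R$. The stabilizer of a leaf of $\wt\F$ is trivial or infinite cyclic, and in the second case it preserves a lift of a closed orbit in that leaf \cite{Barbot95,Fenley94}.

The \emph{translation number} $\tau(\gamma)=\lim_k(\gamma^kx-x)/k$ is a conjugacy invariant. If it is non-zero, then $\gamma$ moves every point of $\R$ in the direction of its sign. For all $x,x'\in\R$,
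\begin{equation}\label{eq:tau}
|\gamma x-x-\tau(\gamma)|\leq1,\qquad |(\gamma x-\gamma x')-(x-x')|\leq1 .
\end{equation}

\begin{theorem}[Goodman \cite{Goodman}, Fenley \cite{Fenley94}]\label{thm:goodman}
For $n\geq5$, the manifold $M(n)$ has a skew Anosov flow with coorientable weak foliations.
\end{theorem}

\section{The contact pair of $M(n)$}\label{sec:pair}

In this section we show that the contact approximations of a taut foliation of $M(n)$ do not depend on the foliation. The figure-eight knot is amphichiral, so $-M(n)$ is the result of $(-n)$-surgery. We need the following case of the classification.

\begin{theorem}[Conway and Min \cite{CM}]\label{thm:CM}
Let $n\geq5$. Up to isotopy, $M(n)$ has exactly $2$ positive cooriented tight contact structures and $-M(n)$ has exactly $n-2$.
\end{theorem}

\begin{proposition}\label{prop:pair}
Let $(\xi_+,\xi_-)$ be the bi-contact structure of the flow in Theorem~\ref{thm:goodman}. Let $\xi'_+$ and $\xi'_-$ be a positive and a negative tight contact structure on $M(n)$ that are homotopic as plane fields. Then, ignoring coorientations, $\xi'_+$ is isotopic to $\xi_+$ and $\xi'_-$ is isotopic to $\xi_-$.
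\end{proposition}

\begin{proof}
We begin with the positive structures. By \cite[Section~3.2]{MN}, $(m,r)$-surgery on the Whitehead link is described by contact $(m-1)$-surgery on a right-handed trefoil with $\tb=1$, together with contact $(-\frac1{r-1})$-surgery on an unknot with $\tb=-1$. The two knots have linking number zero. For $(m,r)=(-1,n)$ the manifold is $M(n)$.

Thus $M(n)$ is Legendrian surgery on one stabilization of the trefoil and $n-1$ push-offs of the unknot. The resulting Stein domain $(W,J)$ is negative definite of rank $n$. The trefoil spans an orthogonal summand $\langle-1\rangle$ and has $\rot=\pm1$, and the unknots have $\rot=0$. Hence $c_1(J)\neq c_1(-J)$. By Theorem~\ref{thm:LM}, the two coorientations of the induced contact structure are not isotopic, and by Theorem~\ref{thm:CM} there are no other positive tight structures. So $\xi'_+$ is isotopic to $\xi_+$ up to coorientation, and
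\[
\theta(\xi'_+)=\theta(\xi_+)=-1-2(n+1)+3n=n-3 .
\]

It follows that $\xi_-$ and $\xi'_-$, regarded as positive structures on $-M(n)$, both have $\theta=3-n$. The figure-eight knot has a Legendrian representative with $\tb=-3$ and $\rot=0$. Stabilizing it $n-4$ times gives $n-3$ different rotation numbers $k$, all with $|k|\leq n-4$. By Theorem~\ref{thm:LM}, Legendrian surgery on these knots gives $n-3$ distinct tight structures on $-M(n)$. They satisfy
\[
\theta=-1-\frac{k^2}{n}>3-n,
\]
because $k^2<n(n-4)$. By Theorem~\ref{thm:CM} only one isotopy class remains, and it contains both $\xi_-$ and $\xi'_-$.
\end{proof}

\section{The classification}\label{sec:classification}

In this section $M$ is a rational homology sphere with a skew Anosov flow, and we use the notation of Section~\ref{subsec:anosov}.

\subsection{Reduction to two lemmas}\label{subsec:reduction}
The first lemma turns information about contact structures into information about closed transversals.

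\begin{lemma}\label{lem:sign}
Let $\G$ be a cooriented taut foliation with continuous tangent plane field. Let $\xi'_\pm$ be contact structures isotopic to $\xi_\pm$, ignoring coorientations. Suppose a smooth vector field $Z$ is transverse to $\G$, $\xi'_+$ and $\xi'_-$. Then the translation numbers of the closed orbits of $Z$ are either all non-negative or all non-positive.
\end{lemma}

The second lemma says that this information determines the foliation.

\begin{lemma}\label{lem:collapse}
Let $\G$ be a cooriented taut foliation whose positive closed transversals all have non-negative translation number. Then $\G$ collapses onto $\F$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:rigidity}]
Let $K_1,K_2$ be positive closed transversals of $\G$. Since $\G$ is $C^1$, we may assume they are smooth, embedded and disjoint. They are then closed orbits of a vector field $Z$ transverse to $\G$. Plane fields close to $T\G$ are transverse to $Z$, so Lemma~\ref{lem:sign} gives $\tau(K_1)\tau(K_2)\geq0$. Therefore Lemma~\ref{lem:collapse} applies to one of the two coorientations of $\G$.
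\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\G$ be a cooriented taut foliation of $M(n)$, and let $K_1,K_2$ be positive closed transversals. By Lemma~\ref{lem:smoothTransversals}, we may assume that $\G$ is regular and that $K_1,K_2$ are closed orbits of a vector field $Z$ transverse to $\G$. By Theorem~\ref{thm:approx}, there are tight contact structures $\xi'_\pm$ of both signs transverse to $Z$. They are homotopic, so Proposition~\ref{prop:pair} and Lemma~\ref{lem:sign} give $\tau(K_1)\tau(K_2)\geq0$. By Lemma~\ref{lem:collapse}, $\G$ collapses onto $\F_n$.

The interiors of the intervals collapsed by the map of leaf spaces define a proper open saturated subset of $M(n)$. If all leaves of $\G$ are dense, this set is empty. The collapsing map then descends to a homeomorphism of $M(n)$ homotopic to the identity. It is isotopic to the identity by Gabai, Meyerhoff and Thurston \cite{GMT}.
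\end{proof}

We prove Lemma~\ref{lem:sign} in Section~\ref{subsec:sign} and Lemma~\ref{lem:collapse} in Section~\ref{subsec:collapse}.

\subsection{Transverse cores of a solid torus}
Let $A$ be an open annulus and orient $A\times\R$. A \emph{core} is a knot isotopic to an essential simple closed curve in $A\times\{0\}$. An embedding of $A$ in the plane embeds $A\times\R$ in $\R^3$, so the framings of a knot correspond to integers. This integer is invariant under framed isotopy and changes sign with the orientation. If $K$ is nowhere vertical, its \emph{writhe} $w(K)$ is the integer of the vertical framing. It is the signed number of crossings of a generic projection to $A$.

Consider $Y=(\R/\Z\times\R)\times\R$ with coordinates $(x,y,z)$, and the cooriented contact structures
\[
\zeta_1=\ker(dy-z\,dx),\qquad \zeta_2=\ker(dx+z\,dy).
\]

\begin{lemma}\label{lem:models}
Orient $Y$ so that $\zeta_i$ is positive, and let $K$ be a core positively transverse to $\zeta_i$. Then $w(K)\leq0$. If $i=2$ and $x\colon K\to\R/\Z$ has degree $-1$, then $w(K)<0$.
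\end{lemma}

\begin{proof}
Let $C=\{y=z=0\}$. Notice that $\partial_z$ is a section of both contact structures.

Suppose $i=1$. Scaling $y$ and $z$ by a small constant moves $K$ into any given neighborhood of the Legendrian curve $C$. Such a neighborhood is contactomorphic to a neighborhood of the Legendrian unknot in $(S^3,\xi_{std})$ with $\tb=-1$ and $\rot=0$. The image of $K$ is an unknot. Since $\rot=0$, the section $\partial_z$ is homotopic to a global section of $\xi_{std}$. Since $\tb=-1$, the embedding adds one negative twist. So $\slk(K)=w(K)-1$, and Theorem~\ref{thm:bennequin} gives $w(K)\leq0$.

Suppose $i=2$, and let $\epsilon=\pm1$ be the degree. Now $C$ is transverse. It has a neighborhood $N$ that is contactomorphic to a neighborhood of the transverse unknot with $\slk=-1$, in such a way that $\partial_z$ gives the Seifert framing. Lift $K$ to the $k$-fold cover of $Y$ and apply the contactomorphism
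\[
(x,y,z)\mapsto\big(x/k,\;y/\sqrt k,\;z/\sqrt k\big).
\]
For large $k$ we obtain a positively transverse core $K_k\subset N$ of degree $\epsilon$ and writhe $k\,w(K)$. A global section of $\xi_{std}$ turns $-1$ times with respect to $\partial_z$ along $C$, so it turns $-\epsilon$ times along $K_k$. Hence
\[
k\,w(K)-\epsilon=\slk(K_k)\leq-1,
\]
which gives both claims.
\end{proof}

For $\gamma\in\Gamma$, write $M_\gamma=\wt M/\langle\gamma\rangle$.

\begin{lemma}\label{lem:core}
Let $K$ be a smooth knot transverse to a cooriented taut foliation $\G$, representing $\gamma\in\Gamma$. If $M_\gamma\cong A\times\R$, then the closed lift of $K$ that generates $\pi_1(M_\gamma)$ is a core.
\end{lemma}

\begin{proof}
Denote this lift again by $K$, and let $\wt K\subset\wt M$ be its preimage. It is a properly embedded line meeting each leaf at most once. Let $U\cong\R^2\times\R$ be the union of the leaves it meets. Then $U\setminus\wt K$ is homotopy equivalent to a circle.

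The complement of $U$ is a locally finite disjoint union of closed sides of leaves. Each of them is simply connected and has connected boundary. So every loop in $\wt M\setminus\wt K$ can be pushed into $U\setminus\wt K$, and $\pi_1(\wt M\setminus\wt K)$ is cyclic. Thus $\pi_1(M_\gamma\setminus K)$ has a cyclic normal subgroup with quotient $\Z$. Its abelianization is $\Z^2$, so it is $\Z^2$.

Take a compact solid torus $V\subset M_\gamma$ that contains $K$ in its interior and whose complement is a collar. The exterior of $K$ in $V$ is irreducible with fundamental group $\Z^2$, so it is $T^2\times I$. Therefore $K$ is a core.
\end{proof}

\subsection{Translation numbers of closed transversals}\label{subsec:sign}
We now place the two contact structures of the flow in the models above. The idea of regarding $\wt M$ as a set of tangent lines to the orbit space appears in the work of Barbot \cite{Barbot01}.

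Coorient the weak foliations by increasing $s$ and $u$. By Theorem~\ref{thm:bicontact}, one of $\xi_\pm$ is transverse to every vector that is positive for both coorientations. Call it $\xi_2$, and coorient it by these vectors. Call the other one $\xi_1$.

\begin{lemma}\label{lem:embedding}
Suppose $\tau(\gamma)\neq0$ and let $\epsilon$ be its sign. Then $A=\Orb/\langle\gamma\rangle$ is an open annulus and $M_\gamma\cong A\times\R$ with $X$ vertical. Let $V=A_0\times[-t,t]$, where $A_0\subset A$ is a compact essential annulus. For $i=1,2$ there is a contact embedding $(V,\xi_i)\to(Y,\zeta_i)$ that covers an embedding of $A_0$ and sends loops in the class $\gamma$ to loops of degree $\epsilon$. For $i=2$ it preserves coorientations.
\end{lemma}

\begin{proof}
The element $\gamma$ moves every point of both leaf spaces in the direction $\epsilon$. So it acts freely and properly on $\Orb$, and $M_\gamma\to A$ is a principal $\R$-bundle over an annulus. This proves the first claim.

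Choose increasing $C^1$ coordinates $\bar s$ and $\bar u$ on the two leaf spaces in which $\gamma$ is translation by $\epsilon$. Then
\[
x=\tfrac12(\bar s+\bar u),\qquad y=\tfrac12(\bar s-\bar u)
\]
define a $C^1$ embedding $A\to\R/\Z\times\R$. At each point, $\xi_2$ is defined by a combination of $d\bar s$ and $d\bar u$ with positive coefficients, and $\xi_1$ by a combination with coefficients of opposite signs. So $\xi_2$ projects to lines transverse to $\partial_x$ and cooriented by it, and $\xi_1$ projects to lines transverse to $\partial_y$.

These conditions are open and $V$ is compact. They continue to hold on $V$ when we replace $(x,y)|_{A_0}$ by a $C^1$-close smooth embedding. On $V$ we then have
\[
\xi_1=\ker(dy-z_1\,dx),\qquad \xi_2=\ker(dx+z_2\,dy)
\]
for smooth functions $z_i$. The contact condition says that $dz_i(X)\neq0$, so $z_i$ is strictly monotone on each vertical segment. Thus $(x,y,z_i)$ is the required embedding.
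\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:sign}]
Relabel $\xi'_\pm$ as $\xi'_1,\xi'_2$, and choose diffeomorphisms $f_i$ isotopic to the identity with $(f_i)_*\xi'_i=\xi_i$. After replacing $Z$ by $-Z$ if necessary, $(f_2)_*Z$ is positively transverse to $\xi_2$. We will show that no closed orbit of $Z$ has negative translation number.

The vector field $v_i=(f_i^{-1})_*X$ is a non-vanishing section of $\xi'_i$, so it defines a non-vanishing section of the plane bundle $TM/Z$. Since $H^1(M;\Z)=0$, the two sections are homotopic. Hence $v_1$ and $v_2$ induce the same framing on every closed orbit of $Z$.

Suppose a closed orbit represents $\gamma$ with $\tau(\gamma)<0$. By Lemmas~\ref{lem:embedding} and~\ref{lem:core}, it lifts to a core $K$ of $M_\gamma\cong A\times\R$. Let $w$ be the integer of its common framing, computed with the orientation of $M$. Lifting the isotopies to $M_\gamma$, we obtain cores $K_i=f_i(K)$ transverse to $\xi_i$. The isotopy takes the framing $v_i$ to the vertical framing, so
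\[
w(K_1)=w(K_2)=w.
\]
Choose $V$ large enough that $K_1$ and $K_2$ are cores of $V$, and apply Lemmas~\ref{lem:embedding} and~\ref{lem:models}. Since $K_2$ is positively transverse of degree $-1$, its inequality is strict. If $\xi_2$ is the positive structure, we get $w<0$ and $-w\leq0$. If $\xi_2$ is the negative structure, we get $-w<0$ and $w\leq0$. Both cases are impossible.
\end{proof}

\subsection{Collapsing onto the Anosov foliation}\label{subsec:collapse}
Let $\G$ be as in Lemma~\ref{lem:collapse}, with leaf space $\Lambda$. We use $\pi$ as a coarse height function, in the spirit of Thurston's slitherings \cite{Thurston:circles}; compare also \cite{Fenley13,FP}. Since $\Gamma$ acts cocompactly and $\pi$ is surjective, (\ref{eq:tau}) has two consequences.
\begin{itemize}
\item[(a)] The difference $|\pi(p)-\pi(q)|$ is bounded in terms of $d(p,q)$.
\item[(b)] For every $b$ there is $R$ such that, for all $p$, the ball of radius $R$ about $p$ contains points with $\pi>\pi(p)+b$ and points with $\pi<\pi(p)-b$.
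\end{itemize}

\begin{lemma}\label{lem:bounded}
There is a constant $C$ such that $\pi(q)\geq\pi(p)-C$ whenever $p\in\ell$, $q\in\ell'$ and $\ell\leq\ell'$. In particular, $\pi$ varies by at most $C$ on each leaf of $\wt\G$.
\end{lemma}

\begin{proof}
For any $p,q\in\wt M$ there is $\gamma$ such that the leaf of $\gamma p$ is greater than the leaf of $q$. For fixed $\gamma$ this is an open condition on $(p,q)$. Since $M\times M$ is compact, we can choose $\gamma$ with $d(q,\gamma p)$ bounded independently of $p$ and $q$.

If $\ell\leq\ell'$, then $\ell<\gamma\ell$. So $\gamma$ is represented by a positive closed transversal and $\tau(\gamma)\geq0$. By (\ref{eq:tau}) we have $\pi(\gamma p)\geq\pi(p)-1$, and (a) completes the proof.
\end{proof}

\begin{lemma}\label{lem:balls}
Both sides of every leaf of $\wt\G$ contain arbitrarily large balls.
\end{lemma}

\begin{proof}
Let $B$ be a closed ball. Choose finitely many compact transverse arcs, each meeting $B$, such that every leaf through $B$ meets one of them. Among the leaves through their lower endpoints, let $\ell_0$ be minimal for the partial order, and take $\ell_1<\ell_0$. By minimality, $\ell_1$ misses all the arcs, and so it misses $B$. The union of $B$ and the arcs is connected and meets $\ell_0\subset\ell_1^+$. Thus $B\subset\ell_1^+$.

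Given a leaf $\ell$, choose $\gamma$ with $\ell<\gamma\ell_1$. Then $\gamma B\subset\ell^+$. The negative side is treated in the same way.
\end{proof}

\begin{proposition}\label{prop:semiconjugacy}
The leaf space $\Lambda$ is a line, and $\psi(\ell)=\sup_\ell\pi$ defines a continuous, non-decreasing, $\Gamma$-equivariant surjection $\psi\colon\Lambda\to\R$. Moreover,
\begin{equation}\label{eq:sides}
\{\pi>\psi(\ell)\}\subset\ell^+,\qquad \{\pi<\psi(\ell)-C\}\subset\ell^- .
\end{equation}
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:bounded}, $\psi$ is finite, and it is clearly equivariant. Call the two sets on the left sides of (\ref{eq:sides}) the top and the bottom of $\ell$. They are connected and disjoint from $\ell$. By Lemma~\ref{lem:balls} and (b), each side of $\ell$ meets one of them. So one side contains the top and the other contains the bottom.

If $\ell<\ell'$, then $\ell'^+\subset\ell^+$, so the same alternative holds for both leaves. Since $\Lambda$ is connected, it holds for all leaves. Hence any two positive sides intersect, and so do any two negative sides. It follows that any two distinct leaves can be labeled $\ell,\ell'$ so that $\ell'\subset\ell^+$ and $\ell\subset\ell'^-$.

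Suppose a sequence of leaves converges to both $\ell$ and $\ell'$. It approaches $\ell$ from the positive side and $\ell'$ from the negative side. So it has a subsequence that is both strictly decreasing and strictly increasing, which is impossible. Thus $\Lambda$ is Hausdorff, and so it is a line.

Now $\ell^+$ is the union of the leaves greater than $\ell$. By Lemma~\ref{lem:bounded}, $\pi$ is bounded below on it, which proves (\ref{eq:sides}). If $\ell<\ell'$, then $\ell\subset\ell'^-$ misses the top of $\ell'$, so $\psi(\ell)\leq\psi(\ell')$. Finally, $\Gamma$ acts minimally on $\R$, so the image of $\psi$ is dense. A monotone map of lines with dense image is continuous and surjective.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:collapse}]
It remains to realize $\psi$ by a map of $\wt M$. The projection $\pi$ is a fiber bundle with contractible fibers. Pulling it back along $\wt M\to\Lambda\to\R$ and dividing by $\Gamma$, we obtain a bundle over $M$ with contractible fibers. A section of this bundle is a continuous equivariant map $f_0\colon\wt M\to\wt M$ sending each leaf $\ell$ into $\pi^{-1}(\psi(\ell))$. It moves points a bounded distance.

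By (\ref{eq:sides}) and (b), every point of $\pi^{-1}(\psi(\ell))$ is a uniformly bounded distance from $\ell$. The leaves of both foliations are uniformly proper. Therefore $f_0\colon\ell\to\pi^{-1}(\psi(\ell))$ is a coarse equivalence of geodesic spaces, and hence a quasi-isometry, with constants independent of $\ell$.

We may assume that $\G$ is regular. A cooriented taut foliation of a rational homology sphere has no invariant transverse measure. So by Candel's theorem \cite{Candel}, both foliations have continuous leafwise hyperbolic metrics. On each leaf, $f_0$ induces a homeomorphism between the circles at infinity. These homeomorphisms vary continuously with the leaf, since $f_0$ is continuous and the quasi-isometry constants are uniform.

Define $f$ on each leaf to be the Douady--Earle extension \cite{DE} of this homeomorphism. The extension is a homeomorphism of hyperbolic planes, it is natural under isometries, and it depends continuously on the boundary map. So $f$ is a continuous equivariant map that induces $\psi$ and is a homeomorphism on each leaf.
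\end{proof}

\section{Smoothness}\label{sec:smooth}

In this section we prove Theorem~\ref{thm:smooth}. It follows from Theorem~\ref{thm:main} and the next result.

\begin{theorem}\label{thm:noC2}
Let $\F$ be the weak stable foliation of a skew Anosov flow on $M$. If a coorientable taut foliation of class $C^2$ collapses onto $\F$, then $\Gamma$ is isomorphic to a cocompact lattice in $\wt{PSL}_2(\R)$. In particular, $M$ is not hyperbolic.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:smooth}]
The flow of Theorem~\ref{thm:goodman} is transitive, so by Asaoka \cite{Asaoka} it is orbit equivalent to a smooth volume-preserving Anosov flow. By Hurder and Katok \cite{HK}, the weak foliations of such a flow are $C^{1+\alpha}$ for every $\alpha<1$. They are taut since they have no compact leaf. The second claim follows from Theorems~\ref{thm:main} and~\ref{thm:noC2}.
\end{proof}

To prove Theorem~\ref{thm:noC2}, we rule out an exceptional minimal set and then construct a transverse projective structure. This strategy is due to Ghys \cite{Ghys87,Ghys93}; see also \cite{Barbot95}. In our case the $C^2$ structure is unrelated to the smooth structure of the flow, so we construct the projective structure by a direct estimate of cross-ratios.

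Let $\G$ be a foliation as in Theorem~\ref{thm:noC2}, and $\psi\colon\Lambda\to\R$ the map of leaf spaces.

\begin{lemma}\label{lem:injective}
The map $\psi$ is a homeomorphism.
\end{lemma}

\begin{proof}
The stabilizer of $\ell\in\Lambda$ fixes $\psi(\ell)$, so it is trivial or infinite cyclic. Hence every leaf of $\G$ is a plane or an annulus. By Theorem~\ref{thm:duminy}, the only minimal set is $M$. So the proper open saturated set defined by the intervals that $\psi$ collapses is empty.
\end{proof}

We use $\psi$ to give the leaf space of $\wt\F$ the $C^2$ structure of $\Lambda$, and we fix a global $C^2$ coordinate. From now on, lengths, derivatives and cross-ratios are taken in this coordinate. Thus $\Gamma$ acts by $C^2$ diffeomorphisms, while $\pi$ is only continuous.

Suppose an element of $\Gamma$ translates a lifted closed orbit in the forward direction, and let $W$ be the weak unstable leaf of that orbit. The backward flow contracts strong unstable leaves. So the iterates of this element contract the open interval $\pi(W)$ to the stable leaf of the orbit, uniformly on compact sets.

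The next lemma is a classical argument going back to Sacksteder.

\begin{lemma}\label{lem:hyperbolic}
Some $\gamma\in\Gamma$ has a fixed point $x_0$ with $\gamma'(x_0)<1$.
\end{lemma}

\begin{proof}
Take two nearby periodic points of $\Orb$ on different stable leaves. By the preceding paragraph, their stabilizers contain elements $a,b$ that map some compact interval $I$ into disjoint subintervals of $I$. The images of $I$ under the $2^k$ positive words of length $k$ are disjoint. So if $c_1,c_2,\dots\in\{a,b\}$ are chosen at random and $h_k=c_k\cdots c_1$, the expected length of $h_kI$ is at most $2^{-k}|I|$. Fix a choice with $\sum_k|h_kI|<\infty$.

Since $\log a'$ and $\log b'$ are Lipschitz on $I$, the variation of $\log h_k'$ on $I$ is bounded independently of $k$. Hence $h_k'<1$ on $I$ for large $k$, and $h_k$ has a fixed point in $I$.
\end{proof}

Fix such $\gamma$ and $x_0$. The element $\gamma$ translates a lifted closed orbit $o$ in the leaf $x_0$. It does so in the forward direction, because $x_0$ is attracting. Let $W$ be the weak unstable leaf of $o$. On a small open interval $U\subset\pi(W)$ about $x_0$, the limit
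\[
\kappa(x)=\lim_{k\to\infty}\frac{\gamma^kx-x_0}{\gamma'(x_0)^k}
\]
is a $C^1$ coordinate in which $\gamma$ is linear. For $\mathbf x=(x_1<x_2<x_3<x_4)$, put
\[
[\mathbf x]=\log\frac{(x_3-x_1)(x_4-x_2)}{(x_4-x_1)(x_3-x_2)} .
\]
Since $\kappa$ is a $C^1$ diffeomorphism and linear maps preserve cross-ratios, for $\mathbf x$ in $U$ we have
\begin{equation}\label{eq:koenigs}
\lim_{k\to\infty}[\gamma^k\mathbf x]=[\kappa\mathbf x].
\end{equation}

\begin{lemma}\label{lem:distortion}
Let $S\subset\Gamma$ be finite and $I$ a compact interval. There is a non-decreasing function $\omega$, with $\omega(\delta)\to0$ as $\delta\to0$, such that
\[
\big|[h\mathbf x]-[\mathbf x]\big|\leq|J|\,\omega(|J|)
\]
whenever $h\in S$ and $\mathbf x$ lies in an interval $J\subset I$.
\end{lemma}

\begin{proof}
As $h$ is $C^2$, the function $L(x,y)=\log\frac{h(x)-h(y)}{x-y}$ extends across the diagonal as a $C^1$ function. We have
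\[
[h\mathbf x]-[\mathbf x]=\int_{x_1}^{x_2}\big(\partial_xL(x,x_4)-\partial_xL(x,x_3)\big)\,dx ,
\]
and $\partial_xL$ is uniformly continuous on $I\times I$.
\end{proof}

\begin{proposition}\label{prop:mobius}
For every $g\in\Gamma$, the map $\kappa\circ g\circ\kappa^{-1}$ is locally a M\"obius transformation wherever it is defined.
\end{proposition}

\begin{proof}
Let $x\in U\cap g^{-1}U$. Choose $p\in W$ and $p'\in g^{-1}W$ on the stable leaf $x$. After moving $p'$ along its orbit, we may assume that $p$ and $p'$ bound an arc $\sigma$ in a strong stable leaf. For $q\in\sigma$, let $\nu_q$ be the strong unstable arc of radius $1$ about $q$, and let $B$ be the union of these arcs. It is compact. Choose a compact interval $J\subset U\cap g^{-1}U$ with $x$ in its interior, such that $J\subset\pi(\nu_q)$ for all $q\in\sigma$. We will show that $[\kappa g\mathbf x]=[\kappa\mathbf x]$ for all $\mathbf x$ in $J$, which proves the proposition.

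Choose a compact set $D\subset\wt M$ whose translates cover $\wt M$. The backward orbits of $p$ and $gp'$ are asymptotic to $o$, so we can take $D$ large enough that they lie in $\bigcup_{k\geq0}\gamma^{-k}D$.

Let $t$ be large. Choose points $q_0=p,q_1,\dots,q_N=p'$ on $\sigma$ such that consecutive points $\phi_{-t}(q_j)$ are at distance at most $1$. Choose $g_j\in\Gamma$ with $g_j\phi_{-t}(q_j)\in D$. We can take
\[
g_0=\gamma^k,\qquad g_N=\gamma^{k'}g,
\]
where $k,k'\to\infty$ as $t\to\infty$. Each $g_{j+1}g_j^{-1}$ sends a point within distance $1$ of $D$ into $D$, so it lies in a finite set $S$ independent of $t$. Whenever $g_i=g_j$ with $i<j$, delete the terms $i+1,\dots,j$. The $g_j$ are then distinct, the first and last elements are unchanged, and consecutive ratios still lie in $S$.

The interval $g_jJ$ is contained in the $\pi$-image of the arc $g_j\phi_{-t}(\nu_{q_j})$. This arc meets $D$, and its length tends to zero uniformly as $t\to\infty$. So all the intervals $g_jJ$ lie in a fixed compact interval $I$, and their lengths are at most some $\delta_t\to0$.

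We claim that each of these intervals meets at most $m$ of them, with $m$ independent of $t$. Suppose $g_iJ$ meets $g_jJ$. Then there are $b_i,b_j\in B$ such that $g_i\phi_{-t}(b_i)$ and $g_j\phi_{-t}(b_j)$ lie on the same weak stable leaf and within distance $1$ of $D$. Since the leaves are uniformly proper, their distance in this leaf is bounded. The forward flow increases distances in weak stable leaves by at most a bounded factor, so $d(g_ib_i,g_jb_j)$ is also bounded. As $B$ is compact, $g_i^{-1}g_j$ lies in a finite set independent of $t$. The $g_j$ are distinct, so the claim follows.

Thus $\sum_j|g_jJ|\leq m|I|$. By Lemma~\ref{lem:distortion},
\[
\big|[\gamma^{k'}g\mathbf x]-[\gamma^k\mathbf x]\big|
\leq\sum_j\big|[g_{j+1}\mathbf x]-[g_j\mathbf x]\big|
\leq m\,|I|\,\omega(\delta_t).
\]
Letting $t\to\infty$ and using (\ref{eq:koenigs}), we obtain $[\kappa g\mathbf x]=[\kappa\mathbf x]$.
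\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:noC2}]
The action on the leaf space is minimal, so the intervals $g^{-1}U$ cover it. By Proposition~\ref{prop:mobius}, the charts $\kappa\circ g$ define a $\Gamma$-invariant projective structure. Its developing map is a local homeomorphism from a line to the universal cover of $\R P^1$, so it is an embedding. It is equivariant for a homomorphism $\Gamma\to\wt{PSL}_2(\R)$. This homomorphism is injective, since some leaves have trivial stabilizer.

We check that the image is discrete. Suppose $g_k\in\Gamma$ converges to the identity in $\wt{PSL}_2(\R)$. Then $g_k$ converges to the identity on the leaf space. The action on $\Orb$ is diagonal, so $g_ko\to o$. Since $o$ covers a closed orbit, its $\Gamma$-orbit is discrete in $\Orb$, and so $g_k$ fixes $o$ for large $k$. The stabilizer of $o$ is cyclic and contains $\gamma$. Its generator therefore has derivative different from $1$ at $x_0$ in the chart $\kappa$, so this stabilizer is discrete. Hence $g_k=1$ for large $k$.

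The group $\wt{PSL}_2(\R)$ is diffeomorphic to $\R^3$. Its quotient by $\Gamma$ is thus a $3$-manifold homotopy equivalent to $M$, and so it is closed. A cocompact lattice in $\wt{PSL}_2(\R)$ has non-trivial center, so $M$ is not hyperbolic.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Asaoka} M.~Asaoka, \emph{On invariant volumes of codimension-one Anosov flows}, Invent. Math. 174 (2008).

\bibitem{BSZ} J.~A. Baldwin, S.~Sivek and J.~Zung, \emph{Pseudo-Anosov flows on hyperbolic L-spaces}, arXiv:2505.21113.

\bibitem{Barbot95} T.~Barbot, \emph{Caract\'erisation des flots d'Anosov en dimension 3 par leurs feuilletages faibles}, Ergodic Theory Dynam. Systems 15 (1995).

\bibitem{Barbot01} T.~Barbot, \emph{Plane affine geometry and Anosov flows}, Ann. Sci. \'Ec. Norm. Sup\'er. 34 (2001).

\bibitem{Bennequin} D.~Bennequin, \emph{Entrelacements et \'equations de Pfaff}, Ast\'erisque 107--108 (1983).

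\bibitem{Bowden} J.~Bowden, \emph{Approximating $C^0$-foliations by contact structures}, Geom. Funct. Anal. 26 (2016).

\bibitem{BC} J.~Bowden and V.~Colin, \emph{On the finiteness of Anosov flows on 3-manifolds via contact geometry}, arXiv:2609.03700.

\bibitem{BM} J.~Bowden and K.~Mann, \emph{$C^0$ stability of boundary actions and inequivalent Anosov flows}, Ann. Sci. \'Ec. Norm. Sup\'er. 55 (2022).

\bibitem{BGW} S.~Boyer, C.~McA. Gordon and L.~Watson, \emph{On L-spaces and left-orderable fundamental groups}, Math. Ann. 356 (2013).

\bibitem{BNR} M.~Brittenham, R.~Naimi and R.~Roberts, \emph{Graph manifolds and taut foliations}, J. Differential Geom. 45 (1997).

\bibitem{Calegari:smoothing} D.~Calegari, \emph{Leafwise smoothing laminations}, Algebr. Geom. Topol. 1 (2001).

\bibitem{Calegari:book} D.~Calegari, \emph{Foliations and the geometry of 3-manifolds}, Oxford University Press, 2007.

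\bibitem{Candel} A.~Candel, \emph{Uniformization of surface laminations}, Ann. Sci. \'Ec. Norm. Sup\'er. 26 (1993).

\bibitem{CC} J.~Cantwell and L.~Conlon, \emph{Endsets of exceptional leaves; a theorem of G.~Duminy}, in Foliations: geometry and dynamics (Warsaw, 2000), World Scientific, 2002.

\bibitem{CF} V.~Colin and S.~Firmo, \emph{Paires de structures de contact sur les vari\'et\'es de dimension trois}, Algebr. Geom. Topol. 11 (2011).

\bibitem{CKR} V.~Colin, W.~H. Kazez and R.~Roberts, \emph{Taut foliations}, Comm. Anal. Geom. 27 (2019).

\bibitem{CM} J.~Conway and H.~Min, \emph{Classification of tight contact structures on surgeries on the figure-eight knot}, Geom. Topol. 24 (2020).

\bibitem{DE} A.~Douady and C.~J. Earle, \emph{Conformally natural extension of homeomorphisms of the circle}, Acta Math. 157 (1986).

\bibitem{ET} Y.~Eliashberg and W.~P. Thurston, \emph{Confoliations}, University Lecture Series 13, Amer. Math. Soc., 1998.

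\bibitem{Fenley94} S.~R. Fenley, \emph{Anosov flows in 3-manifolds}, Ann. of Math. 139 (1994).

\bibitem{Fenley13} S.~R. Fenley, \emph{Rigidity of pseudo-Anosov flows transverse to $\R$-covered foliations}, Comment. Math. Helv. 88 (2013).

\bibitem{FP} S.~R. Fenley and R.~Potrie, \emph{Minimality of the action on the universal circle of uniform foliations}, Groups Geom. Dyn. 15 (2021).

\bibitem{Gabai} D.~Gabai, \emph{Foliations and the topology of 3-manifolds}, J. Differential Geom. 18 (1983).

\bibitem{GMT} D.~Gabai, G.~R. Meyerhoff and N.~Thurston, \emph{Homotopy hyperbolic 3-manifolds are hyperbolic}, Ann. of Math. 157 (2003).

\bibitem{Ghys87} \'E.~Ghys, \emph{Classe d'Euler et minimal exceptionnel}, Topology 26 (1987).

\bibitem{Ghys93} \'E.~Ghys, \emph{Rigidit\'e diff\'erentiable des groupes fuchsiens}, Publ. Math. IH\'ES 78 (1993).

\bibitem{GS} \'E.~Ghys and V.~Sergiescu, \emph{Stabilit\'e et conjugaison diff\'erentiable pour certains feuilletages}, Topology 19 (1980).

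\bibitem{Gompf} R.~E. Gompf, \emph{Handlebody construction of Stein surfaces}, Ann. of Math. 148 (1998).

\bibitem{Goodman} S.~Goodman, \emph{Dehn surgery on Anosov flows}, in Geometric dynamics, Lecture Notes in Math. 1007, Springer, 1983.

\bibitem{HP} M.~W. Hirsch and C.~C. Pugh, \emph{Stable manifolds and hyperbolic sets}, Proc. Sympos. Pure Math. 14 (1970).

\bibitem{HK} S.~Hurder and A.~Katok, \emph{Differentiability, rigidity and Godbillon--Vey classes for Anosov flows}, Publ. Math. IH\'ES 72 (1990).

\bibitem{Juhasz} A.~Juh\'asz, \emph{A survey of Heegaard Floer homology}, in New ideas in low dimensional topology, World Scientific, 2015.

\bibitem{KR17} W.~H. Kazez and R.~Roberts, \emph{$C^0$ approximations of foliations}, Geom. Topol. 21 (2017).

\bibitem{KR19} W.~H. Kazez and R.~Roberts, \emph{$C^{1,0}$ foliation theory}, Algebr. Geom. Topol. 19 (2019).

\bibitem{LM} P.~Lisca and G.~Mati\'c, \emph{Tight contact structures and Seiberg--Witten invariants}, Invent. Math. 129 (1997).

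\bibitem{Massoni} T.~Massoni, \emph{Taut foliations and contact pairs in dimension three}, arXiv:2405.15635.

\bibitem{Matsumoto} S.~Matsumoto, \emph{Some remarks on foliated $S^1$ bundles}, Invent. Math. 90 (1987).

\bibitem{MN} H.~Min and I.~Nonino, \emph{Tight contact structures on a family of hyperbolic L-spaces}, arXiv:2311.14103.

\bibitem{Mitsumatsu} Y.~Mitsumatsu, \emph{Anosov flows and non-Stein symplectic manifolds}, Ann. Inst. Fourier 45 (1995).

\bibitem{RSS} R.~Roberts, J.~Shareshian and M.~Stein, \emph{Infinitely many hyperbolic 3-manifolds which contain no Reebless foliation}, J. Amer. Math. Soc. 16 (2003).

\bibitem{Schwider} T.~Schwider, \emph{The classification of essential laminations in Dehn surgeries on the figure-eight knot}, Ph.D. thesis, University of Michigan, 2001.

\bibitem{Thurston:notes} W.~P. Thurston, \emph{The geometry and topology of three-manifolds}, Princeton lecture notes, 1979.

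\bibitem{Thurston:circles} W.~P. Thurston, \emph{Three-manifolds, foliations and circles, I}, arXiv:math/9712268.

\bibitem{Yu} B.~Yu, \emph{Anosov flows on Dehn surgeries on the figure-eight knot}, Duke Math. J. 172 (2023).

\end{thebibliography}

\end{document}
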